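\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Gm}{{\mathbf{G}}_{\rm{m}}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\Tb}{\overline{T}}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GO}{GO}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{\textbf{COMMUTATIVITY OF GROUPS OF\\ $R$-EQUIVALENCE CLASSES}}
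\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove over an arbitrary field $K$ that the group $G(K)/R$ is commutative for every absolutely almost simple group $G$ of classical type, and for every reductive group of classical type whose simple factors avoid one family in type $D_n$, $n$ odd. We also prove that $G(K)/R$ is solvable for every reductive group with no anisotropic factor of type $E_8$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Manin's $R$-equivalence \cite{manin}, which identifies rational points that can be joined by a chain of rational curves, is one of the basic tools in the study of rationality and weak approximation for algebraic groups. For a smooth connected affine group $G$ over a field $K$, the points $R$-equivalent to the identity form a normal subgroup $RG(K)$, and the quotient is denoted by $G(K)/R$. Its study began with the work of Colliot-Th\'el\`ene and Sansuc on tori \cite{cts}. Among its instances are the reduced Whitehead group ${\rm{SK}}_1$ of a central simple algebra \cite{vosk}, and the Whitehead groups of the Kneser--Tits problem \cite{gilleKT}.

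An old question asks whether $G(K)/R$ is commutative whenever $G$ is reductive; see \cite{gilleKT} and \cite{scavia}. Reductivity is needed here, as Scavia has given unipotent counterexamples over imperfect fields \cite{scavia}. For general fields, the main positive results come from computing $G(K)/R$ explicitly. This was done by Voskresenskii for ${\rm{SL}}_1$ of a central simple algebra \cite{vosk}, by Merkurjev for adjoint classical groups in characteristic not $2$ \cite{merkurjev}, and by Chernousov and Merkurjev for special unitary groups \cite{cmunitary} and for spin groups of quadratic forms \cite{cmspin}. There are also results for special fields, such as global fields \cite{gilleglobal} and certain fields of dimension two \cite{cgp}.

Knowing the answer for simply connected and adjoint groups does not by itself give it for other groups with the same root system. The reason is that the rational points of a reductive group need not be generated by the points of its center and those of the simply connected cover of its derived group. Our approach avoids computing $G(K)/R$, and deals with all groups having a given adjoint group at once. In order to state the results, we need some terminology.

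\begin{definition}
\label{factordef}
Let $G$ be a reductive $K$-group. Write the simply connected cover of its derived group as $\prod_i \Res_{K_i/K}(H_i)$, with $K_i/K$ finite separable and $H_i$ absolutely almost simple over $K_i$. We call the $H_i$ the {\em simple factors} of $G$. A simple factor is {\em classical} when it has type $A$, $B$, $C$, or $D$ and is not a trialitarian form of $D_4$. Otherwise it is {\em exceptional}.

A classical factor of type $D_n$ is the spin group of a quadratic pair on a central simple algebra of degree $2n$ \cite[\S26]{kmrt}. We call it {\em odd quaternionic} when $n \geq 5$ is odd and this algebra is not split (in which case it has index $2$).
\end{definition}

Our main result is the following.

\begin{theorem}
\label{main}
Let $K$ be a field and $G$ a reductive $K$-group. Let $L$ be a Levi subgroup of a parabolic $K$-subgroup of $G$, for instance $G$ itself or the centralizer of a maximal split torus. If every simple factor of $L$ is classical and none is odd quaternionic, then $G(K)/R$ is commutative.
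\end{theorem}

No assumption is made on the characteristic, the center, or the isogeny type. In particular, the question has an affirmative answer for all reductive groups built from factors of types $A_n$, $B_n$, $C_n$, non-trialitarian factors of type $D_{2n}$, and spin groups of quadratic forms. For the most familiar isogeny types there is no need to exclude the odd quaternionic factors.

\begin{theorem}
\label{simple}
Let $K$ be a field and $G$ a semisimple $K$-group all of whose simple factors are classical. If $G$ is absolutely almost simple, or simply connected, or adjoint, then $G(K)/R$ is commutative.
\end{theorem}

We do not settle the question for all reductive groups. The cases that remain are those involving odd quaternionic or exceptional factors, and for these we prove the following.

\begin{theorem}
\label{exceptional}
Let $K$ be a field and $G$ a reductive $K$-group.
\begin{itemize}
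\item[(i)] If $G$ is simply connected, absolutely almost simple, and exceptional, then $G(K)/R$ is killed by $30$ in type $E_8$ and by $6$ in all other types.
\item[(ii)] If $G$ has no anisotropic simple factor of type $E_8$, then $G(K)/R$ is solvable.
\item[(iii)] If the absolute Galois group of $K$ is a pro-$2$ group and $G$ has no odd quaternionic factor, then $G(K)/R$ is commutative.
\end{itemize}
\end{theorem}

Let us record a consequence for the Kneser--Tits problem. Recall that the Whitehead group $W(K, G)$ is the quotient of $G(K)$ by the subgroup generated by the $K$-points of the unipotent radicals of the parabolic $K$-subgroups.

\begin{corollary}
Let $G$ be an isotropic, simply connected, absolutely almost simple group over an infinite field $K$. Then $W(K, G)$ is solvable. It is commutative if the anisotropic kernel of $G$ has no exceptional or odd quaternionic factor.
\end{corollary}

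\begin{proof}
One has $W(K, G) = G(K)/R$ by \cite[Th.\,7.2]{gilleKT}. Now apply Theorems \ref{main} and \ref{exceptional}(ii).
\end{proof}

Here is an outline of the proof of Theorem \ref{main}. Let $H$ be a simply connected group and $\Hb$ its adjoint quotient. The commutator map of $H$ descends to a morphism $c\colon \Hb \times \Hb \rightarrow H$, and every commutator in a reductive group with adjoint quotient $\Hb$ is the image of a value of $c$. It is therefore enough to show that $c$ sends rational points into $RH(K)$. Both of our main arguments exploit the identity
\begin{equation}
\label{squares}
xyx^{-1}y^{-1} = x^2\,(x^{-1}y)^2\,y^{-2}.
\end{equation}

When the center of $H$ is killed by $2$, the squaring map of $H$ also descends to $\Hb$. Thus (\ref{squares}) replaces a question about two elements, which need not lie in any proper algebraic subgroup, by a question about one element, which may be moved into a maximal torus. To illustrate, suppose that $H$ has type $C_n$. On a maximal torus the descended squaring map is $t \mapsto \prod_{\beta} \beta^{\vee}(\beta(t))$, where $\beta$ runs over the long roots up to sign. It therefore factors through a torus on whose cocharacter lattice the Galois group acts by signed permutations, and all rational points of such a torus are $R$-equivalent. A variant of this argument handles types $B_n$ and $D_{2n}$.

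In types $A_n$ ($n \geq 2$) and $D_{2n+1}$ the squaring map does not descend. For unitary groups we instead show that a normalized squaring map on similitudes is multiplicative modulo $RH(K)$. We do this by extending it to a rational map on the whole of the ambient algebra, and then observing that the associated cocycle is constant up to $R$-equivalence. For quadratic forms we show that any two classes in $\Hb(K)/R$ can be represented in a common torus.

The paper is organized as follows. In \S\ref{reductionsection} we reduce the problem to the study of the map $c$. In \S\ref{powersection} we analyze power maps by means of tori. In \S\ref{unitarysection} and \S\ref{quadraticsection} we treat unitary groups and spin groups of quadratic forms. Finally, in \S\ref{proofsection} we prove the three theorems stated above.

\subsection{Notation And Conventions}

We write $K$ for a field of arbitrary characteristic, $\Kb$ for an algebraic closure, and $\Res$ for Weil restriction. Reductive groups are connected, and centers are scheme-theoretic. We put $[x, y] := xyx^{-1}y^{-1}$.

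For a smooth connected affine $K$-group $G$, the set $RG(K)$ consists of the values $\phi(1)$, where $\phi\colon \A^1_K \dashrightarrow G$ is a rational map defined at $0$ and $1$ with $\phi(0) = 1$. Since such maps can be multiplied, inverted, and conjugated, this is a normal subgroup, and its cosets are the $R$-equivalence classes. We write $g \sim g'$ when $g$ and $g'$ lie in the same class.

\section{Reduction to simple groups}
\label{reductionsection}

In this section we reduce the commutativity of $G(K)/R$ to a property of the simple factors. We begin with some standard facts.

\begin{lemma}
\label{basic}
Let $G$ and $G'$ be smooth connected affine $K$-groups.
\begin{itemize}
\item[(i)] If $U$ is open in an affine space and $f\colon U \rightarrow G$ is a $K$-morphism, then $f(U(K))$ lies in a single $R$-equivalence class.
\item[(ii)] If $f\colon G \rightarrow G'$ is a morphism of $K$-schemes and $g \sim g'$, then $f(g) \sim f(g')$.
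\item[(iii)] If $G = \Res_{E/K}(H)$ with $E/K$ finite separable, then $RH(E) \subset RG(K)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), restrict $f$ to the line through two given points. For (ii), write $g' = g\phi(1)$ with $\phi(0) = 1$, and consider $t \mapsto f(g)^{-1}f(g\phi(t))$. For (iii), a morphism $U \rightarrow H$ from an open subscheme $U \subset \A^1_E$ containing $0$ and $1$ induces a morphism $\Res_{E/K}(U) \rightarrow G$. Restrict this to the line $\A^1_K \subset \Res_{E/K}(\A^1_E)$.
\end{proof}

\begin{lemma}
\label{moving}
Let $G$ be a reductive group over an infinite field $K$. Every $R$-equivalence class is Zariski dense in $G$, and contains a point of some maximal $K$-torus. If $L$ is a Levi subgroup of a parabolic $K$-subgroup, then $L(K)/R \rightarrow G(K)/R$ is surjective.
\end{lemma}

\begin{proof}
The group $G$ is unirational over $K$ \cite[Th.\,18.2]{borel}. By Lemma \ref{basic}(i), some class is dense, so by translation all of them are. Each class therefore meets the open set of regular semisimple elements. Such an element lies in the identity component of its centralizer, which is a maximal $K$-torus.

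Each class also meets the open cell $U^- \times L \times U^+ \subset G$, where $U^{\pm}$ are the unipotent radicals of two opposite parabolic subgroups with Levi subgroup $L$. As $K$-schemes the $U^{\pm}$ are affine spaces, so $U^{\pm}(K) \subset RG(K)$. This gives the last assertion.
\end{proof}

Let $H$ be a simply connected semisimple $K$-group, with center $Z_H$ and adjoint quotient $\Hb := H/Z_H$. The commutator map of $H$ is invariant under translation by $Z_H \times Z_H$. By faithfully flat descent, it induces a $K$-morphism
\[
c\colon \Hb \times \Hb \longrightarrow H;
\]
compare \cite[\S2.0]{deligne}. By Lemma \ref{basic}(ii), the class of $c(x, y)$ depends only on the classes of $x, y \in \Hb(K)$.

\begin{definition}
We say that $H$ has {\em $R$-trivial commutators} when $c(x, y) \in RH(K)$ for all $x, y \in \Hb(K)$.
\end{definition}

\begin{proposition}
\label{reduction}
Let $G$ be a reductive $K$-group with simple factors $H_i/K_i$. The commutator subgroup of $G(K)/R$ lies in the image of the natural homomorphism $\prod_i H_i(K_i)/R \rightarrow G(K)/R$. If every $H_i$ has $R$-trivial commutators, then $G(K)/R$ is commutative.
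\end{proposition}

\begin{proof}
The homomorphism is well-defined by Lemma \ref{basic}. Let $H := \prod_i \Res_{K_i/K}(H_i)$, so that we have maps $H \rightarrow G \rightarrow \Hb$. If $g, g' \in G(K)$ have images $x, x' \in \Hb(K)$, then $[g, g']$ is the image of $c(x, x')$. Indeed, this may be checked over $\Kb$, where every element of $G$ is the product of a central element and an element coming from $H$. Because $c$ is compatible with products and Weil restriction, both assertions follow.
\end{proof}

\begin{remark}
\label{finitefields}
If $K$ is finite, then $H$ is quasi-split by Lang's theorem. Hence $H(K)$ is generated by the $K$-points of the unipotent radicals of two opposite Borel subgroups \cite{steinberg}, and $H(K)/R = 1$. By Proposition \ref{reduction}, all three theorems of the introduction hold for finite fields. {\em From now on we assume that $K$ is infinite.}
\end{remark}

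\section{Power maps}
\label{powersection}

In this section we show that certain power maps are trivial on $R$-equivalence classes. This will dispose of types $B_n$, $C_n$, and $D_{2n}$, and will also give the bounds for the exceptional types.

\begin{definition}
A Galois lattice is {\em monomial} when it has a basis which the Galois group permutes up to sign. A $K$-torus is {\em monomial} when its cocharacter lattice is.
\end{definition}

\begin{lemma}
\label{monomial}
If $S$ is a monomial $K$-torus, then $S(K)/R = 1$.
\end{lemma}

\begin{proof}
Decomposing the basis into orbits up to sign, we see that the lattice is a direct sum of lattices induced from rank one lattices for open subgroups. So $S$ is a product of Weil restrictions of one-dimensional tori. A one-dimensional torus is open in a smooth conic with a rational point, so all of its rational points are $R$-equivalent. Now use Lemma \ref{basic}(iii).
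\end{proof}

For the rest of this section, $H$ is a simply connected, absolutely almost simple $K$-group of rank $n$. Given a maximal $K$-torus $T \subset H$ with image $\Tb \subset \Hb$, the cocharacter lattices of $T$ and $\Tb$ are the coroot lattice $Q^{\vee}$ and the coweight lattice $P^{\vee} \supset Q^{\vee}$.

If $mP^{\vee} \subset Q^{\vee}$, then $m$ kills $Z_H$, so the $m$th power map of $H$ descends to a morphism of schemes
\[
\pi_m\colon \Hb \longrightarrow H.
\]
Its restriction to $\Tb$ is the homomorphism corresponding to $m\colon P^{\vee} \rightarrow Q^{\vee}$. For $r \geq 1$ we have $\pi_{mr}(x) = \pi_m(x)^r$.

To a finite Galois-stable set $\Psi = -\Psi$ of nonzero weights we attach the monomial lattice
\[
\Lambda_{\Psi} := \Big(\bigoplus_{\beta \in \Psi} \Z e_{\beta}\Big)\Big/\langle e_{\beta} + e_{-\beta}\rangle.
\]

\begin{proposition}
\label{rootpower}
Let $\Psi$ be the set of all roots of $H$ of one given length, and let $m := \#\Psi/n$. Then $\pi_m$ is defined, and $\pi_m(\Hb(K)) \subset RH(K)$. In particular, $m$ kills $H(K)/R$.
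\end{proposition}

\begin{proof}
Fix a maximal $K$-torus. The Galois group acts by automorphisms of the root system, hence preserves $\Psi$. Consider the Galois-equivariant maps
\[
P^{\vee} \longrightarrow \Lambda_{\Psi} \longrightarrow Q^{\vee}, \qquad \lambda \mapsto \sum_{\beta \in \Psi/\pm} \langle \beta, \lambda\rangle e_{\beta}, \qquad e_{\beta} \mapsto \beta^{\vee}.
\]
Their composite commutes with the Weyl group, whose reflection representation is absolutely irreducible, so it is a scalar. Its trace is $\sum_{\Psi/\pm} \langle \beta, \beta^{\vee}\rangle = \#\Psi$, so the scalar is $m$. Thus $m$ is an integer with $mP^{\vee} \subset Q^{\vee}$, and $\pi_m|_{\Tb}$ factors through a monomial torus. By Lemma \ref{monomial}, $\pi_m(\Tb(K)) \subset RH(K)$.

By Lemma \ref{moving}, every $x \in \Hb(K)$ is $R$-equivalent to a point of some such $\Tb$. Hence $\pi_m(x) \sim 1$ by Lemma \ref{basic}(ii). Taking for $x$ the image of $g \in H(K)$ gives $g^m \sim 1$.
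\end{proof}

We will use the following values of $m$. They come from the short roots in type $B_n$ and from the long roots in the other types.
\begin{equation}
\label{table}
\begin{array}{c|cccccccc}
\mbox{type} & B_n & C_n & D_n & G_2 & F_4 & E_6 & E_7 & E_8 \\ \hline
m & 2 & 2 & 2n-2 & 3 & 6 & 12 & 18 & 30
\end{array}
\end{equation}
Replacing roots by minuscule weights yields further information.

\begin{proposition}
\label{weightpower}
The group $H(K)/R$ is killed by $2$ if $H$ is classical of type $D_n$, by $18$ if $H$ has type $E_6$, and by $12$ if $H$ has type $E_7$.
\end{proposition}

\begin{proof}
By Lemmas \ref{moving} and \ref{monomial}, it suffices to show that for every maximal $K$-torus, multiplication by the stated integer on $Q^{\vee}$ factors equivariantly through a monomial lattice.

In type $D_n$ there are coordinates in which $Q^{\vee} \subset \Z^n$ is the sublattice of vectors with even sum and the Galois group acts by signed permutations. For $n \neq 4$, this is because every automorphism of the root system has this form. For $n = 4$, it is because $H$ is not trialitarian, so that the Galois group fixes an outer vertex of the Dynkin diagram. The required factorization is $Q^{\vee} \subset \Z^n \xrightarrow{2} Q^{\vee}$.

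In types $E_6$ and $E_7$, identify weights with coweights by means of the invariant form in which roots have squared length $2$. Let $\Psi$ be the union of the Weyl orbits of the minuscule fundamental weights. It consists of $27$ opposite pairs of squared length $4/3$ in type $E_6$, and of $28$ opposite pairs of squared length $3/2$ in type $E_7$. Consider
\[
Q^{\vee} \longrightarrow \Lambda_{\Psi} \longrightarrow P^{\vee}, \qquad \lambda \mapsto \sum_{\omega \in \Psi/\pm} (\omega, \lambda)e_{\omega}, \qquad e_{\omega} \mapsto \omega.
\]
As before, the composite is a scalar. Its trace is $36$ in type $E_6$ and $42$ in type $E_7$, so the scalar is $6$ in both cases. Now compose with $3\colon P^{\vee} \rightarrow Q^{\vee}$ in type $E_6$, and with $2\colon P^{\vee} \rightarrow Q^{\vee}$ in type $E_7$.
\end{proof}

\begin{lemma}
\label{criterion}
Suppose that $2$ kills both $Z_H$ and $H(K)/R$, and that the integer $m$ of Proposition $\ref{rootpower}$ is congruent to $2$ modulo $4$. Then $H$ has $R$-trivial commutators.
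\end{lemma}

\begin{proof}
For $x \in \Hb(K)$ we have $\pi_2(x) \sim \pi_2(x)^{m/2} = \pi_m(x) \sim 1$, because $m/2$ is odd. Applying (\ref{squares}) to lifts of $x$ and $y$ in $H(\Kb)$, we obtain
\[
c(x, y) = \pi_2(x)\,\pi_2(x^{-1}y)\,\pi_2(y)^{-1} \in RH(K). \qedhere
\]
\end{proof}

\begin{proposition}
\label{BCD}
If $H$ has type $B_n$ or $C_n$, or is classical of type $D_n$ with $n$ even, then $H$ has $R$-trivial commutators.
\end{proposition}

\begin{proof}
In each case $2$ kills $Z_H$, and $m \equiv 2 \pmod 4$ by (\ref{table}). The group $H(K)/R$ is killed by $2$, by Proposition \ref{rootpower} in types $B_n$ and $C_n$, and by Proposition \ref{weightpower} in type $D_n$. So Lemma \ref{criterion} applies.
\end{proof}

\section{Unitary groups}
\label{unitarysection}

In this section we treat type $A$. Here $H = \SU(B, *)$, where $B$ is an Azumaya algebra over a quadratic \'etale $K$-algebra $Z$, and $*$ is a $K$-linear involution of $B$ inducing the nontrivial automorphism of $Z$ \cite[\S26]{kmrt}. (The inner forms correspond to $Z = K \times K$.) Thus $H$ is the kernel of the reduced norm on the unitary group ${\rm{U}}(B, *)$.

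A {\em similitude} is an element $g \in B$ such that $\nu(g) := g^*g$ lies in $K^{\times}$. By Hilbert's Theorem 90, $\Hb(K)$ is the group of similitudes modulo $Z^{\times}$. The map $c$ is induced by the commutator in $B^{\times}$. For a similitude $g$, put
\[
\sigma(g) := g(g^*)^{-1} = g^2/\nu(g) \in {\rm{U}}(B, *)(K).
\]
The element $w(w^*)^{-1}$ is not unitary for general $w \in B^{\times}$. The next lemma corrects it without changing its reduced norm. Writing unitary elements in the form $a(a^*)^{-1}$ is familiar from Wall's unitary spinor norm \cite{wall} and from \cite{cmunitary}.

\begin{lemma}
\label{extension}
Regard $B$ and $Z$ as affine spaces over $K$. There are an open subscheme $\mathcal{U} \subset B$ consisting of invertible elements and a $K$-morphism $\delta\colon \mathcal{U} \rightarrow {\rm{U}}(B, *)$ with the following two properties:
\begin{itemize}
\item[(i)] $\Nrd(\delta(w)) = \Nrd(w)/\Nrd(w)^*$.
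\item[(ii)] For each similitude $g$, there is a dense open subscheme of $Z$ whose $K$-points $\theta$ satisfy $\theta g \in \mathcal{U}(K)$ and $\delta(\theta g) = (\theta/\theta^*)\sigma(g)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $S := \{s \in B \mid s^* = s\}$. For $w \in B$, define a $K$-linear map
\[
\ell_w\colon S \longrightarrow S, \qquad s \mapsto ws + sw^*.
\]
Let $\mathcal{U}$ be the open locus on which $w$ is invertible, $\ell_w$ is bijective, and $s_w := \ell_w^{-1}(1)$ is invertible. For $w \in \mathcal{U}$, put $a := ws_w$. Then $a + a^* = 1$, so $a$ commutes with $a^*$. It follows that
\[
\delta(w) := a(a^*)^{-1}
\]
is unitary. Since $a^* = s_ww^*$, the factors $\Nrd(s_w)$ cancel, and (i) holds.

For (ii), let $w := \theta g$. We claim that $\ell_w$ is bijective and $w + w^*$ is invertible for $\theta$ in a dense open subscheme of $Z$. These are open conditions, so it is enough to satisfy them at one geometric point. Over $\Kb$ we have $B = M \times M^{\rm{op}}$ for a matrix algebra $M$, with $*$ exchanging the factors, and the first projection identifies $S$ with $M$. Writing $g = (g_1, g_2)$ and $\theta = (\theta_1, \theta_2)$, we have under this identification
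\[
\ell_w(s) = \theta_1g_1s + \theta_2sg_2, \qquad w + w^* = \theta_1g_1 + \theta_2g_2.
\]
Both conditions hold at $\theta = (1, 0)$, which proves the claim.

Now let $\theta$ be an invertible $K$-point of this open subscheme. The element $w$ commutes with $w^* = \theta^*\nu(g)g^{-1}$, so $s_w = (w + w^*)^{-1}$. This is invertible and commutes with $w$ and $w^*$. Hence $w \in \mathcal{U}(K)$ and $\delta(w) = w(w^*)^{-1} = (\theta/\theta^*)\sigma(g)$.
\end{proof}

\begin{proposition}
\label{typeA}
If $H$ has type $A_n$, then $H$ has $R$-trivial commutators.
\end{proposition}

\begin{proof}
Let $x$ and $y$ be similitudes. On the open subscheme $\mathcal{U} \cap x^{-1}\mathcal{U}$ of $B$, define
\[
F(w) := \sigma(x)^{-1}\delta(xw)\delta(w)^{-1}.
\]
By Lemma \ref{extension}(i), $\Nrd(F(w)) = 1$ identically, so $F$ is a morphism into $H$. Because $K$ is infinite, we may choose $\theta \in Z^{\times}$ for which Lemma \ref{extension}(ii) applies to each of $1$, $x$, $y$, and $xy$. The element $\theta/\theta^*$ is central and $\nu$ is multiplicative, so $F(\theta) = 1$ and
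\[
F(\theta y) = \sigma(x)^{-1}\sigma(xy)\sigma(y)^{-1} = x^{-2}(xy)^2y^{-2} = [x^{-1}, y].
\]
Lemma \ref{basic}(i) now shows that $[x^{-1}, y] \in RH(K)$. As $x$ and $y$ are arbitrary, we are done.
\end{proof}

\section{Quadratic forms}
\label{quadraticsection}

In this section we treat spin groups of quadratic forms of even dimension. Let $q$ be a quadratic form on a $K$-vector space $V$ of dimension $2n$ whose polar form $b$ is nondegenerate. A {\em similitude} with {\em multiplier} $\lambda \in K^{\times}$ is an automorphism $x$ of $V$ such that $q \circ x = \lambda q$. It is {\em proper} when it lies in the identity component $\GO^+(q)$ of the group of similitudes. We write $\SO(q)$ for the identity component of the orthogonal group. A {\em hyperbolic basis} is a basis $e_1, f_1, \dots, e_n, f_n$ such that $q(\sum_i s_ie_i + t_if_i) = \sum_i s_it_i$.

The first lemma is a version of the classical decomposition of a form into binary forms having a given multiplier; see \cite{elmanlam}. We include a proof that works in all characteristics.

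\begin{lemma}
\label{involution}
Let $\lambda$ be the multiplier of a similitude of $q$. Then there is a similitude $x$ over $K$ with multiplier $\lambda$ such that, in some hyperbolic basis of $V_{\Kb}$,
\[
xe_i = \sqrt{\lambda}f_i, \qquad xf_i = \sqrt{\lambda}e_i.
\]
In particular, $x^2 = \lambda$.
\end{lemma}

\begin{proof}
We induct on $n$, the case $n = 0$ being empty. Choose $v \in V$ with $q(v) \neq 0$. The affine quadric $\{w \mid q(w) = \lambda q(v)\}$ is smooth and geometrically irreducible, and it has a $K$-point by hypothesis. It is therefore rational, so its $K$-points are dense. The function $b(v, w)$ is not constant on it, because the quadric does not lie in a hyperplane. We may thus choose $w \in V$ with $q(w) = \lambda q(v)$ and $b(v, w)^2 \neq 4\lambda q(v)^2$. This inequality says that $v$ and $w$ span a plane $W$ on which $b$ is nondegenerate.

Define $x$ on $W$ by $xv := w$ and $xw := \lambda v$. This is a similitude of $W$ with multiplier $\lambda$, and $x/\sqrt{\lambda}$ is a non-scalar isometry of $W_{\Kb}$ with square $1$. An isometry preserving both isotropic lines has the form ${\rm{diag}}(t, t^{-1})$, and is scalar if its square is $1$. So $x$ exchanges the two isotropic lines. After rescaling a hyperbolic basis of $W_{\Kb}$, it has the asserted form.

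Finally, $q \simeq \lambda q$ and $q|_W \simeq \lambda q|_W$. Witt cancellation \cite[\S8]{ekm} gives $q|_{W^{\perp}} \simeq \lambda q|_{W^{\perp}}$, and we apply the inductive hypothesis to $W^{\perp}$.
\end{proof}

\begin{proposition}
\label{commontorus}
Let $\lambda$ and $\mu$ be multipliers of similitudes of $q$. Then there is a maximal $K$-torus $T \subset \GO^+(q)$ such that $\lambda$ and $\mu$ are both multipliers of elements of $T(K)$.
\end{proposition}

\begin{proof}
Choose $x$ and $y$ as in Lemma \ref{involution}, with multipliers $\lambda$ and $\mu$, and with hyperbolic bases $e_i, f_i$ and $e_i', f_i'$. We first arrange that $xy$ has $2n$ distinct eigenvalues, none of which has square $\lambda\mu$.

For $u \in \SO(q)$, this property of $x \cdot uyu^{-1}$ is an open condition on $u$. To see that it is nonempty, choose $a_1, \dots, a_n \in \Kb^{\times}$ such that the $2n$ elements $a_i^{\pm 2}$ are distinct. Let $u$ be the isometry $e_i' \mapsto a_ie_i$, $f_i' \mapsto a_i^{-1}f_i$. If $u \notin \SO(q)(\Kb)$, precompose it with the reflection exchanging $e_1'$ and $f_1'$. This reflection commutes with $y$, so $uyu^{-1}$ is unchanged. The eigenvalues of $x \cdot uyu^{-1}$ are then $\sqrt{\lambda}\sqrt{\mu}\,a_i^{\pm 2}$, as required. Since $\SO(q)(K)$ is dense, we may replace $y$ by a conjugate over $K$ and assume that $z := xy$ has the stated property.

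It follows that $E := K[z]$ is an \'etale algebra of degree $2n$, and that $V$ is a free $E$-module of rank one. From $x^2 = \lambda$ and $y^2 = \mu$ we obtain
\[
xzx^{-1} = yzy^{-1} = yx = \lambda\mu z^{-1}.
\]
Thus conjugation by $x$ and conjugation by $y$ induce the same involution $\iota$ of $E$.

The similitude $z$ has multiplier $\lambda\mu$. By our condition on its eigenvalues, each eigenvector is isotropic. Moreover, eigenvectors with eigenvalues $\zeta$ and $\zeta'$ are orthogonal unless $\zeta\zeta' = \lambda\mu$. So $V_{\Kb}$ has a hyperbolic basis of eigenvectors. In this basis $E_{\Kb}$ is the algebra of diagonal matrices, and $\iota$ exchanges the two entries belonging to each hyperbolic pair. Therefore
\[
T := \{\xi \in \Res_{E/K}(\Gm) \mid \iota(\xi)\xi \in \Gm\}
\]
is a maximal $K$-torus of $\GO^+(q)$, and $\xi \in T$ has multiplier $\iota(\xi)\xi$.

Let $v$ generate the $E$-module $V$, and write $xv = \xi v$ and $yv = \eta v$ with $\xi, \eta \in E$. Then
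\[
\lambda v = x(\xi v) = \iota(\xi)xv = \iota(\xi)\xi v.
\]
So $\xi \in T(K)$ has multiplier $\lambda$. In the same way, $\eta \in T(K)$ has multiplier $\mu$.
\end{proof}

\begin{proposition}
\label{splitD}
For $n \geq 3$, the group $H = \Spin(q)$ has $R$-trivial commutators.
\end{proposition}

\begin{proof}
By Hilbert's Theorem 90, $\Hb(K) = \GO^+(q)(K)/K^{\times}$. Every maximal $K$-torus of $\SO(q)$ is monomial, because its weights on $V$ consist of a basis of the character lattice and its negative. Hence $\SO(q)(K)/R = 1$ by Lemmas \ref{moving} and \ref{monomial}. Two proper similitudes with the same multiplier differ by an element of $\SO(q)(K)$, so they are $R$-equivalent.

By Proposition \ref{commontorus}, any two elements of $\Hb(K)$ are therefore $R$-equivalent to elements of a single maximal torus. The map $c$ is trivial on pairs of such elements, because the preimage of that torus in $H$ is a torus.
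\end{proof}

\section{Structure of the group of $R$-equivalence classes}
\label{proofsection}

In this section we assemble the results above to prove the theorems of the introduction. Recall that finite fields were dealt with in Remark \ref{finitefields}.

\begin{theorem}$($Theorem $\ref{main})$
Let $G$ be a reductive $K$-group, and let $L$ be a Levi subgroup of a parabolic $K$-subgroup of $G$. If every simple factor of $L$ is classical and none is odd quaternionic, then $G(K)/R$ is commutative.
\end{theorem}

\begin{proof}
By Lemma \ref{moving}, we may assume that $G = L$. By Proposition \ref{reduction}, it suffices to show that each simple factor has $R$-trivial commutators. For type $A_n$, which includes $D_3 = A_3$, this is Proposition \ref{typeA}. For types $B_n$ and $C_n$, and for $D_n$ with $n$ even, it is Proposition \ref{BCD}. A factor of type $D_n$ with $n \geq 5$ odd comes by hypothesis from a quadratic pair on a split algebra. It is thus the spin group of a quadratic form \cite[\S5]{kmrt}, and Proposition \ref{splitD} applies.
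\end{proof}

\begin{theorem}$($Theorem $\ref{simple})$
Let $G$ be a semisimple $K$-group all of whose simple factors are classical. If $G$ is absolutely almost simple, or simply connected, or adjoint, then $G(K)/R$ is commutative.
\end{theorem}

\begin{proof}
Simply connected and adjoint groups are products of Weil restrictions of absolutely almost simple groups. By Lemma \ref{basic}(iii), we may therefore assume that $G$ is absolutely almost simple. By Theorem \ref{main}, we may further assume that it has type $D_n$ with $n \geq 5$ odd.

Let $Y$ be the cocharacter lattice of a maximal $K$-torus. Since $P^{\vee}/Q^{\vee}$ is cyclic of order $4$, $Y$ is one of the three lattices $Q^{\vee} \subset \Z^n \subset P^{\vee}$. Both inclusions have index $2$, so in each case $2\colon Y \rightarrow Y$ factors through the monomial lattice $\Z^n$. By Lemmas \ref{moving} and \ref{monomial}, $G(K)/R$ is killed by $2$, hence is commutative.
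\end{proof}

\begin{theorem}$($Theorem $\ref{exceptional})$
Let $G$ be a reductive $K$-group.
\begin{itemize}
\item[(i)] If $G$ is simply connected, absolutely almost simple, and exceptional, then $G(K)/R$ is killed by $30$ in type $E_8$ and by $6$ in all other types.
\item[(ii)] If $G$ has no anisotropic simple factor of type $E_8$, then $G(K)/R$ is solvable.
\item[(iii)] If the absolute Galois group of $K$ is a pro-$2$ group and $G$ has no odd quaternionic factor, then $G(K)/R$ is commutative.
\end{itemize}
\end{theorem}

\begin{proof}
(i) For types $D_4$, $G_2$, $F_4$, and $E_8$, use Proposition \ref{rootpower} and (\ref{table}). In types $E_6$ and $E_7$, Propositions \ref{rootpower} and \ref{weightpower} together show that $G(K)/R$ is killed by both $12$ and $18$, hence by $6$.

(ii) Let $L$ be a Levi subgroup of a minimal parabolic $K$-subgroup. A simple factor of $L$ of type $E_8$ would be an anisotropic simple factor of $G$, so there is none. By Lemma \ref{moving} and Proposition \ref{reduction}, it suffices to show that $H_i(K_i)/R$ is solvable for each simple factor $H_i$ of $L$. For classical factors this follows from Theorem \ref{simple}. For the others, the group is killed by $6$ by (i).

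It remains to recall why a group killed by $6$ is solvable. Such a group is locally finite by M.\,Hall's theorem \cite{hall}, so it is enough to bound the derived length in the finite case. A finite group killed by $6$ is solvable by Burnside's theorem. Its Sylow $2$-subgroups are abelian, so its $2$-length is at most one \cite{hallhigman}. It therefore has a normal series whose three quotients are killed by $3$, $2$, and $3$. Groups killed by $3$ are metabelian, so the derived length is at most $5$.

(iii) We first note that, for every reductive $K$-group $G'$, each element of $G'(K)/R$ has $2$-power order. By Lemma \ref{moving}, it suffices to check this for a torus $T$. If $E/K$ is a finite Galois splitting field, then the $[E:K]$th power map of $T$ factors through the monomial torus $\Res_{E/K}(T_E)$, and $[E:K]$ is a power of $2$.

The hypothesis on $K$ passes to finite separable extensions. By Proposition \ref{reduction} and the proof of Theorem \ref{main}, it is therefore enough to show that an exceptional simply connected group $H$ over $K$ has $R$-trivial commutators. By (i) and the previous paragraph, $H(K)/R$ is killed by $2$. In types $D_4$, $F_4$, $E_7$, and $E_8$, we conclude by Lemma \ref{criterion} and (\ref{table}).

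In types $G_2$ and $E_6$, the map $\pi_3$ is defined. Every element of $\Hb(K)/R$ has $2$-power order, hence is a cube, and $x^3$ is the image of $\pi_3(x)$. So $H(K) \rightarrow \Hb(K)/R$ is surjective. Each $c(x, y)$ is then $R$-equivalent to a commutator of two elements of $H(K)$. Such a commutator lies in $RH(K)$, because $H(K)/R$ is killed by $2$.
\end{proof}

\begin{remark}
By Proposition \ref{reduction}, the restriction on odd quaternionic factors in Theorem \ref{main} could be removed if these groups had $R$-trivial commutators. We do not know whether they do. The argument of \S\ref{powersection} does not apply because their centers are not killed by $2$, and that of \S\ref{quadraticsection} uses the natural representation, which is not defined over $K$.
\end{remark}

\begin{thebibliography}{KMRT}

\bibitem[Bor]{borel} A.\,Borel, {\em Linear Algebraic Groups}, 2nd ed., Graduate Texts in Mathematics 126, Springer, 1991.

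\bibitem[CM1]{cmunitary} V.\,Chernousov, A.\,Merkurjev, {\em $R$-equivalence and special unitary groups}, J.\,Algebra 209 (1998).

\bibitem[CM2]{cmspin} V.\,Chernousov, A.\,Merkurjev, {\em $R$-equivalence in spinor groups}, J.\,Amer.\,Math.\,Soc.\,14 (2001).

\bibitem[CGP]{cgp} J.-L.\,Colliot-Th\'el\`ene, P.\,Gille, R.\,Parimala, {\em Arithmetic of linear algebraic groups over two-dimensional geometric fields}, Duke Math.\,J.\,121 (2004).

\bibitem[CS]{cts} J.-L.\,Colliot-Th\'el\`ene, J.-J.\,Sansuc, {\em La $R$-\'equivalence sur les tores}, Ann.\,Sci.\,\'Ecole Norm.\,Sup.\,10 (1977).

\bibitem[Del]{deligne} P.\,Deligne, {\em Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc.\,Sympos.\,Pure Math.\,33, Part 2, 1979.

\bibitem[EKM]{ekm} R.\,Elman, N.\,Karpenko, A.\,Merkurjev, {\em The Algebraic and Geometric Theory of Quadratic Forms}, AMS Colloquium Publications 56, 2008.

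\bibitem[EL]{elmanlam} R.\,Elman, T.\,Y.\,Lam, {\em Quadratic forms and the $u$-invariant I}, Math.\,Z.\,131 (1973).

\bibitem[Gi1]{gilleglobal} P.\,Gille, {\em La $R$-\'equivalence sur les groupes alg\'ebriques r\'eductifs d\'efinis sur un corps global}, Publ.\,Math.\,IH\'ES 86 (1997).

\bibitem[Gi2]{gilleKT} P.\,Gille, {\em Le probl\`eme de Kneser--Tits}, S\'eminaire Bourbaki, Exp.\,983, Ast\'erisque 326 (2009).

\bibitem[Hal]{hall} M.\,Hall, {\em Solution of the Burnside problem for exponent six}, Illinois J.\,Math.\,2 (1958).

\bibitem[HH]{hallhigman} P.\,Hall, G.\,Higman, {\em On the $p$-length of $p$-soluble groups and reduction theorems for Burnside's problem}, Proc.\,London Math.\,Soc.\,6 (1956).

\bibitem[KMRT]{kmrt} M.-A.\,Knus, A.\,Merkurjev, M.\,Rost, J.-P.\,Tignol, {\em The Book of Involutions}, AMS Colloquium Publications 44, 1998.

\bibitem[Man]{manin} Yu.\,I.\,Manin, {\em Cubic Forms: Algebra, Geometry, Arithmetic}, 2nd ed., North-Holland, 1986.

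\bibitem[Mer]{merkurjev} A.\,Merkurjev, {\em $R$-equivalence and rationality problem for semisimple adjoint classical algebraic groups}, Publ.\,Math.\,IH\'ES 84 (1996).

\bibitem[Sca]{scavia} F.\,Scavia, {\em Pathologies du groupe des classes de $R$-\'equivalence d'un groupe alg\'ebrique lin\'eaire}, arXiv:2112.13604.

\bibitem[Ste]{steinberg} R.\,Steinberg, {\em Lectures on Chevalley Groups}, University Lecture Series 66, AMS, 2016.

\bibitem[Vos]{vosk} V.\,E.\,Voskresenskii, {\em Algebraic Groups and Their Birational Invariants}, Translations of Mathematical Monographs 179, AMS, 1998.

\bibitem[Wal]{wall} G.\,E.\,Wall, {\em The structure of a unitary factor group}, Publ.\,Math.\,IH\'ES 1 (1959).

\end{thebibliography}

\end{document}
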